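\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bigO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mm}{\mathfrak m}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Singular boundary points in the random normal matrix model and pole-free solutions of the first Painlev\'e hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the local eigenvalue statistics of random normal matrices are universal at every singular boundary point of the droplet near which the potential is real analytic and strictly subharmonic. Near such a point the eigenvalues concentrate along a curve. Their correlations along this curve are described at a cusp by the pole-free solution to an even member of the Painlev\'e I hierarchy, and at a double point by a kernel of Painlev\'e II type. We also obtain double scaling limits, and we show that the outermost eigenvalue at a cusp follows a higher order Tracy-Widom law.
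\end{abstract}

\section{Introduction and statement of results}

In the random normal matrix model with potential $Q$, the eigenvalues $w_1,\ldots,w_n\in\C$ have the joint distribution
\begin{equation}
\frac1{Z_{n,N}}\prod_{i<j}|w_i-w_j|^2\prod_{j=1}^n e^{-NQ(w_j)}\,dA(w_j),
\end{equation}
where $dA$ is Lebesgue measure. They form a determinantal point process with kernel
\begin{equation}
\mathbf K_{n,N}(w,w')=e^{-\frac N2(Q(w)+Q(w'))}\sum_{j=0}^{n-1}P_j(w)\overline{P_j(w')},
\end{equation}
where the $P_j$ are the orthonormal polynomials for $e^{-NQ}dA$. We assume that $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, that it is finite on a set of positive area, and that $\liminf_{w\to\infty}Q(w)/\log|w|^2>1$. Let $\mu$ be the probability measure which minimizes $\iint\log|w-w'|^{-1}d\mu\, d\mu+\int Q\,d\mu$. Its support $S$ is called the droplet, and we assume that $Q$ is $C^2$ near $S$. Then $d\mu=\pi^{-1}\partial\bar\partial Q\,1_S\,dA$, and for a suitable constant the $C^1$ function
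\[
\check Q(w)=2\int\log|w-w'|\,d\mu(w')+\mathrm{const}
\]
satisfies \cite{ST,HM}
\begin{equation}\label{EL}
U:=Q-\check Q=0\ \mbox{ on $S$},\qquad U\geq0\ \mbox{ almost everywhere}.
\end{equation}

Let $p\in\partial S$. Suppose that $Q$ is real analytic near $p$ and that $\Delta_0:=\partial\bar\partial Q(p)>0$. Then $\C\setminus S$ has a local Schwarz function \cite{HS}, and Sakai's theorem \cite{Sakai} leaves three possibilities. Either $\partial S$ is a regular analytic arc near $p$, or $p$ is a cusp, or $p$ is a double point. In the last two cases we call $p$ \emph{singular}. After a translation and a rotation we then have $p=0$, and near $0$
\begin{equation}\label{shape}
S=\left\{x+iy:\ x\in E,\ |y-y_0(x)|\leq\tfrac12b(x)|x|^{\nu-1}\right\}.
\end{equation}
Here $y_0$ and $b$ are real analytic, $y_0(0)=y_0'(0)=0$, $b(0)>0$, and
\begin{align*}
&E=(-\infty,0], &&\nu=m+\tfrac32, &&\mbox{at a cusp},\\
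&E=\R, &&\nu=m+1, &&\mbox{at a double point}.
\end{align*}
The positive integer $m$ is even. At a double point this holds because the two boundary arcs do not cross. At a cusp it follows from (\ref{EL}), see \cite{KN,AKMW} and the proof of Lemma \ref{lemma: local}.

In the bulk of $S$, the scaling limit of $\mathbf K_{n,n}$ is the Ginibre kernel \cite{AHM}. At regular boundary points one finds the error function kernel, see Hedenmalm and Wennman \cite{HW} and also \cite{AKM,CW}. Much less is known at singular points. Ameur, Kang, Makarov, and Wennman \cite{AKMW} showed that the limit on the usual scale $N^{-1/2}$ is trivial there, and they obtained non-trivial limits by moving the center of the rescaling into the droplet. Kr\"uger, Lee, and Yang \cite{KLY} found an anisotropic Painlev\'e II limit at a double point with $m=2$. They did this for the Ginibre potential with a point charge, whose orthogonal polynomials are characterized by a Riemann-Hilbert (RH) problem \cite{BBLM}. A relation between cusps and the KdV and Painlev\'e I hierarchies was predicted in the physics literature \cite{TBAZW,BAZW}. As far as we know, the limiting kernel at the tip of a cusp has not been obtained for any potential, and universality has not been proved at either type of singular point. We will settle both questions.

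\medskip

We begin with the limiting kernels. For $s\in\R$ and $\zeta\in\C\setminus E$, let
\begin{equation}\label{theta}
\theta_s(\zeta)=\begin{cases}\frac2\nu\zeta^\nu+s\zeta^{1/2},&\mbox{at a cusp},\\[.5ex]
\pm i\left(\frac2\nu\zeta^\nu-s\zeta\right)\ \mbox{ for $\pm\Im\zeta>0$},&\mbox{at a double point},\end{cases}
\end{equation}
with principal branches. The function $\Re\theta_s$ extends continuously to $\C$, vanishes on $E$, and is bounded below on $\R$. We have
\begin{equation}\label{mm}
\Re\theta_s=\Re\theta_0+s\,\mm,\qquad \mm(\zeta)=\begin{cases}\Re\zeta^{1/2},&\mbox{at a cusp},\\ |\Im\zeta|,&\mbox{at a double point}.\end{cases}
\end{equation}
The function $\mm\geq0$ is homogeneous of degree $h$, where $h=\frac12$ at a cusp and $h=1$ at a double point. Write $\mathcal H_s$ for the space of entire functions $F$ such that $F\in L^2(\R)$ and $Fe^{\Re\theta_s}$ is bounded on $\C$.

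\begin{proposition}\label{prop: kernel}
Let $m$ be even and positive. For every $s\in\R$ there is an entire function $\psi=\psi(\cdot\,;s):\C\to\C^2$ such that the kernel
\begin{equation}\label{def K}
K_s(u,v)=\frac{\psi_1(u)\psi_2(v)-\psi_2(u)\psi_1(v)}{2\pi i(v-u)}
\end{equation}
has the properties
\begin{itemize}
\item[(i)] $K_s(u,\cdot)\in\mathcal H_s$, and $F(u)=\int_\R K_s(u,x)F(x)dx$ for all $F\in\mathcal H_s$ and $u\in\C$,
\item[(ii)] $K_s(u,\bar v)=\int_\R K_s(u,x)\overline{K_s(v,x)}dx$,
\item[(iii)] $K_s(u,v)$ is continuous in $(s,u,v)\in\R\times\C^2$.
\end{itemize}
\end{proposition}

\begin{remark}
Property (i) determines $K_s$. At a cusp, $\psi$ comes from the RH problem by which Claeys \cite{C} constructed a real pole-free solution $q(s)$ to the $m$-th member of the Painlev\'e I hierarchy. For $m=2$ this equation is
\[
q_{ssss}=4s-40q^3+10q_s^2+20qq_{ss}.
\]
The Lax pair in \cite{C} gives $\psi_2=\partial_s\psi_1$ and $\partial_s^2\psi_1=(\zeta+2q(s))\psi_1$. Up to normalization, $K_s$ is the kernel associated with singular edges of Hermitian ensembles \cite{CV2,CIK}. At a double point with $m=2$, it is a rescaled version of the Hastings-McLeod kernel of \cite{BI,CK}.
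\end{remark}

\subsection{Critical behavior of the correlation kernel}

The map $\gamma(z)=z+iy_0(z)$ is conformal near $0$ and sends $E$ to the midline of (\ref{shape}). We rescale differently along this line and across it:
\begin{equation}\label{scales}
w_N(u,\eta)=\gamma\left(\frac u{\kappa_N}+\frac{i\eta}{\lambda_N}\right),\qquad
\kappa_N=\left(\frac{N\Delta_0b(0)}2\right)^{1/\nu},\qquad \lambda_N=(2N\Delta_0)^{1/2}.
\end{equation}

\begin{theorem}\label{theorem: main}
Let $p$ be a singular boundary point of the droplet, and let $n=N$. There are functions $c_N$ of modulus $1$ such that, with $s=0$,
\begin{equation}\label{limit}
\lim_{N\to\infty}\frac{c_N(u,\eta)\overline{c_N(v,\xi)}}{\kappa_N\lambda_N}\,\mathbf K_{n,N}\big(w_N(u,\eta),w_N(v,\xi)\big)=K_s(u,v)\,\frac{e^{-(\eta^2+\xi^2)/2}}{\sqrt\pi},
\end{equation}
uniformly for $(u,\eta,v,\xi)$ in compact subsets of $\R^4$.
\end{theorem}

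\begin{remark}
The factors $c_N$ cancel in all correlation functions. In the limit, the coordinates $u$ of the eigenvalues thus form the determinantal process on $\R$ with kernel $K_0$, and the coordinates $\eta$ are independent Gaussians. For a cusp with $m=2$, the two length scales are $N^{-2/7}$ and $N^{-1/2}$. The eigenvalue intensity at $p$ is $\bigO(\kappa_N\lambda_N)=o(N)$, in agreement with \cite{AKMW}.
\end{remark}

\begin{remark}
Theorem \ref{theorem: main} makes no assumption on the shape of $S$ away from $p$. The droplet may be disconnected, and it may have holes and other singular points. The function $U$ may vanish outside $S$.
\end{remark}

\subsection{Double scaling limits and the tip of a cusp}

When $n/N$ increases through $1$, the droplet grows through the singularity. This gives rise to non-zero values of $s$. Let $g$ be the Green function of the unbounded component of $\C\setminus S$ with pole at infinity, extended by $0$ to $\C$. Put
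\[
g_0=\lim_{t\searrow0}\frac{g(t)}{\sqrt t}\quad\mbox{at a cusp},\qquad g_0=\lim_{t\searrow0}\frac{g(it)+g(-it)}{2t}\quad\mbox{at a double point}.
\]

\begin{theorem}\label{theorem: double}
Assume that $Q$ is real analytic with $\partial\bar\partial Q>0$ near $\partial S$, and that $U>0$ outside $S$. Assume that $p$ is the only singular point of $\partial S$, and that it lies on the boundary of the unbounded component of $\C\setminus S$. Then $g_0>0$, and (\ref{limit}) holds in the double scaling limit where $n,N\to\infty$ in such a way that
\begin{equation}\label{sN}
s_N:=-g_0\,\frac{n-N}{\kappa_N^{h}}\to s\in\R.
\end{equation}
\end{theorem}

\begin{corollary}\label{corollary}
Let $p$ be a cusp, in the setting of Theorem \ref{theorem: main} or of Theorem \ref{theorem: double}, and let $r_0>0$ be sufficiently small. Write $X_N$ for the largest value of $\kappa_N\Re z$ among the points $|z|<r_0$ for which $\gamma(z)$ is an eigenvalue. Then
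\begin{equation}
\lim_{N\to\infty}\mathrm{Prob}(X_N\leq A)=\det(I-K_s)_{L^2(A,\infty)},\qquad A\in\R.
\end{equation}
\end{corollary}

Up to normalization, these determinants are the higher order Tracy-Widom distributions of Claeys, Its, and Krasovsky \cite{CIK}.

\subsubsection*{Outline}

We follow the scheme of \cite{C}. A vanishing lemma shows that a model problem with phase $\theta_s$ is solvable for all real $s$, and its solution serves as a local parametrix at the critical point. For a general $Q$, however, there is no finite RH problem to which this parametrix could be matched. We will match it to the extremal problem that defines $\mathbf K_{n,N}(w,w)$.

In Section \ref{section 2} we prove Proposition \ref{prop: kernel}. We also show that the model solution almost reproduces functions which are controlled only crudely, and only on a large disk.

In Section \ref{section 3} we apply this to weighted polynomials, and we obtain an upper bound for the kernel in terms of $K_{s-\sigma}$. A $\bar\partial$-correction then turns $K_{s+2\sigma}$ into a polynomial, which gives a lower bound. The two bounds agree as $\sigma\to0$ because the model solution has no pole at $s$.

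The comparison of a polynomial reproducing kernel with a space of entire functions has been used before, on the line \cite{Lub} and in the plane \cite{AKM,CW}. The use of H\"ormander's estimate with the weight $\check Q$ is standard, see \cite{AHM}.

\section{Model problems and limiting kernels}\label{section 2}

For each $s\in\R$ we will construct two $\C^2$-valued functions $\psi$ and $\phi$ with the following properties.

\subsubsection*{Model problem for $\psi$ and $\phi$:}
\begin{itemize}
\item[(a)] $\psi$ is entire, and $\phi$ is analytic in $\C\setminus\R$. The function $\phi$ has continuous boundary values $\phi_\pm$ on $\R\setminus\{0\}$, and $\phi_+-\phi_-=\psi$.
\item[(b)] $\det(\psi(\zeta),\phi(\zeta))=1$.
\item[(c)] For all $\zeta$,
\begin{equation}\label{bounds}
|\psi(\zeta)|\leq C(1+|\zeta|)^{1/4}e^{-\Re\theta_s(\zeta)},\qquad |\phi(\zeta)|\leq C(1+|\zeta|)^{1/4}e^{\Re\theta_s(\zeta)}.
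\end{equation}
\item[(d)] $\psi$ is continuous in $s$, locally uniformly in $\zeta$.
\end{itemize}

\subsection{The model problem at a cusp}

Let $\Gamma_1,\Gamma_2,\Gamma_3,\Gamma_4$ be the rays $\arg\zeta=0,\ \frac{2m+2}{2m+3}\pi,\ \pi,\ -\frac{2m+2}{2m+3}\pi$, all oriented from left to right.

\subsubsection*{RH problem for $\Psi$:}
\begin{itemize}
\item[(a)] $\Psi:\C\setminus\bigcup_j\overline{\Gamma_j}\to\C^{2\times2}$ is analytic, and it is bounded near $0$.
\item[(b)] The boundary values are continuous away from $0$ and satisfy $\Psi_+=\Psi_-J$, with
\[
J=\begin{pmatrix}1&1\\0&1\end{pmatrix}\mbox{ on }\Gamma_1,\qquad
J=\begin{pmatrix}1&0\\1&1\end{pmatrix}\mbox{ on }\Gamma_2\cup\Gamma_4,\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\mbox{ on }\Gamma_3.
\]
\item[(c)] As $\zeta\to\infty$, with $\sigma_3=\mathrm{diag}(1,-1)$,
\[
\Psi(\zeta)=\zeta^{-\sigma_3/4}\frac1{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix}e^{-\pi i\sigma_3/4}\left(I+\bigO(\zeta^{-1/2})\right)e^{-\theta_s(\zeta)\sigma_3}.
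\]
\end{itemize}

It is proved in \cite[Section 2.1]{C}, and for $m=2$ in \cite{CV1}, that for even $m$ this problem has a solution for every real $s$, which depends analytically on $s$. We use the case $t_1=\ldots=t_{m-1}=0$ of that result.

Let $\phi$ be the second column of $\Psi$. It has no jump on $\Gamma_2\cup\Gamma_4$. With $\Psi^{(1)}$ the first column, put
\[
\psi=\Psi^{(1)}\ \mbox{ for $|\arg\zeta|<\tfrac{2m+2}{2m+3}\pi$},\qquad \psi=\Psi^{(1)}\pm\phi\ \mbox{ for $\tfrac{2m+2}{2m+3}\pi<\pm\arg\zeta<\pi$}.
\]
The jump relations show that $\psi$ is entire and that $\phi_+-\phi_-=\psi$ on $\Gamma_1$ and $\Gamma_3$. By Liouville's theorem, $\det(\psi,\phi)=\det\Psi=1$. In the two sectors next to $\Gamma_3$ we have $\Re\theta_s\leq0$ for large $\zeta$, because $m$ is even. Therefore (\ref{bounds}) follows from condition (c) for $\Psi$. Property (d) follows from the analytic dependence on $s$.

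\subsection{The model problem at a double point}

For $m=2$ the construction below is a form of the Hastings-McLeod RH problem \cite{CK}; for higher $m$ compare \cite{CCG}. We include it in order to have (a)--(d) for all even $m$.

Let $\vartheta(\zeta)=\frac2\nu\zeta^\nu-s\zeta$. Since $\nu\geq3$ is odd, $e^{\pm2i\vartheta}$ is bounded for $0\leq\pm\Im\zeta\leq2$, and it is $\bigO(e^{-c|\zeta|^2})$ for $\frac12\leq\pm\Im\zeta\leq2$. With $e_1,e_2$ the standard basis of $\C^2$, consider the equations
\begin{align}
\alpha(\zeta)&=e_1+\frac1{2\pi i}\int_{\R+i}\frac{e^{2i\vartheta(t)}\beta(t)}{t-\zeta}dt,&&\Im\zeta<1,\label{alpha}\\
\beta(\zeta)&=e_2-\frac1{2\pi i}\int_{\R-i}\frac{e^{-2i\vartheta(t)}\alpha(t)}{t-\zeta}dt,&&\Im\zeta>-1.\label{beta}
\end{align}
The unknowns are the bounded continuous functions $\alpha|_{\R-i}$ and $\beta|_{\R+i}$. The integral operator is compact by the Arzel\`a-Ascoli theorem, and it is norm continuous in $s$.

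For any solution, the Plemelj formula extends $\alpha$ and $\beta$ to entire functions. Put $\psi=\alpha e^{-i\vartheta}+\beta e^{i\vartheta}$. As $\zeta\to\infty$ we have $\alpha=e_1+\bigO(\zeta^{-1})$ for $\Im\zeta\leq\frac12$ and $\beta=e_2+\bigO(\zeta^{-1})$ for $\Im\zeta\geq-\frac12$. The same formula gives
\begin{align}
\psi e^{i\vartheta}&=e_1+1_{\{\Im\zeta<1\}}\,\beta e^{2i\vartheta}+\bigO(\zeta^{-1}),&&\Im\zeta\geq0,\label{up}\\
\psi e^{-i\vartheta}&=e_2+1_{\{\Im\zeta>-1\}}\,\alpha e^{-2i\vartheta}+\bigO(\zeta^{-1}),&&\Im\zeta\leq0.\label{down}
\end{align}

\begin{lemma}{\bf (Vanishing lemma)}
For real $s$, the system (\ref{alpha})--(\ref{beta}) with $e_1,e_2$ replaced by $0$ has only the zero solution.
\end{lemma}
\begin{proof}
We may take $\alpha$ and $\beta$ scalar. The function $\psi(\zeta)e^{i\vartheta(\zeta)}\overline{\alpha(\bar\zeta)}$ is analytic and $\bigO(\zeta^{-2})$ in the closed upper half plane. The same is true for $\psi(\zeta)e^{-i\vartheta(\zeta)}\overline{\beta(\bar\zeta)}$ in the closed lower half plane. Both functions therefore have integral $0$ over $\R$. Their sum on $\R$ is $|\psi|^2$, so $\psi\equiv0$ and $\alpha=-\beta e^{2i\vartheta}$. Now $\alpha$ is bounded in the half plane $\Im\zeta\leq\frac12$, and it is $\bigO(e^{-c|\zeta|^2})$ on the boundary. Its logarithmic integral diverges, so $\alpha\equiv0$. Then also $\beta\equiv0$.
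\end{proof}

By the Fredholm alternative, (\ref{alpha})--(\ref{beta}) has a unique solution for each real $s$, and this solution is continuous in $s$. Define
\[
\phi=\beta e^{i\vartheta}\ \mbox{ for $\Im\zeta>0$},\qquad \phi=-\alpha e^{-i\vartheta}\ \mbox{ for $\Im\zeta<0$}.
\]
Properties (a) and (d) are clear, and (c) follows from (\ref{up})--(\ref{down}). Finally, $\det(\psi,\phi)=\det(\alpha,\beta)$ is entire, it is bounded by (\ref{up})--(\ref{down}), and it tends to $1$ as $\zeta\to+i\infty$. This gives (b).

\subsection{The reproducing property}

In both cases we define $K_s$ by (\ref{def K}). By (\ref{bounds}), for $u$ in a compact set,
\begin{equation}\label{K bound}
|K_s(u,\zeta)|\leq C(1+|\zeta|)^{-3/4}e^{-\Re\theta_s(\zeta)},\qquad\zeta\in\C.
\end{equation}
In particular $K_s(u,\cdot)\in\mathcal H_s$. The next lemma is our substitute for the matching of a local parametrix. It tolerates a large loss in the growth estimate for $F$.

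\begin{lemma}\label{lemma: reproducing}
Fix $s\in\R$. Let $L$ be large, and let $F$ be analytic on $|\zeta|\leq L$ with
\begin{equation}\label{hyp F}
\int_{-L}^L|F(x)|^2dx\leq2,\qquad |F(\zeta)|\leq\exp\left(L^{1/9}-\Re\theta_s(\zeta)\right).
\end{equation}
Then
\begin{equation}\label{F bound}
|F(u)|\leq C\left(\|K_s(u,\cdot)\|_{L^2(\R)}+|\psi(u)|\right),\qquad |u|\leq\tfrac12L^{1/2},
\end{equation}
with $C$ independent of $F$, $L$, and $u$. Moreover, uniformly in $F$ and for $u$ in compact sets,
\begin{equation}\label{F repr}
F(u)=\int_{-L}^LK_s(u,x)F(x)dx+o(1),\qquad\mbox{as $L\to\infty$}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\ell=L^{1/2}$ and $E_\ell=\{x\in E:|x|\geq\ell\}$, and define
\[
R(\zeta)=\begin{cases}\exp\left(1-(1+\zeta/\ell)^{1/4}\right),&\mbox{at a cusp},\\
\exp\left(1-(1-\zeta^2/\ell^2)^{1/8}\right),&\mbox{at a double point}.\end{cases}
\]
This function is analytic in $\C\setminus E_\ell$. It satisfies $|R|\leq e$ everywhere, $|R|\geq e^{-1}$ for $|\zeta|\leq\ell/2$, and $|R|\leq\exp(-\frac12L^{1/8})$ for $|\zeta|=L$. As $L\to\infty$, $R\to1$ locally uniformly.

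By continuity we may assume that $u\notin\R$. Let $|u|\leq\ell/2$, and integrate
\[
H(\zeta)=R(\zeta)F(\zeta)\frac{\det(\psi(u),\phi(\zeta))}{2\pi i(\zeta-u)}
\]
over the boundaries of the upper and lower halves of the disk $|\zeta|<L$. By property (b),
\[
R(u)F(u)=\int_{-L}^L(H_+-H_-)dx+\oint_{|\zeta|=L}H\,d\zeta.
\]
On $[-L,L]\setminus E_\ell$, property (a) gives $H_+-H_-=RF\,K_s(u,\cdot)$. On $E_\ell$ we have $\Re\theta_s=0$, hence $|H_\pm(x)|\leq C|\psi(u)||F(x)||x|^{-3/4}$. By the Cauchy-Schwarz inequality, this part contributes at most $C|\psi(u)|\ell^{-1/4}$. On the circle, the factors $e^{\pm\Re\theta_s}$ in (\ref{bounds}) and (\ref{hyp F}) cancel, and the integral is at most $C|\psi(u)|L^{1/4}\exp(L^{1/9}-\frac12L^{1/8})$. It follows that
\[
R(u)F(u)=\int_{[-L,L]\setminus E_\ell}R(x)F(x)K_s(u,x)dx+\bigO\left(|\psi(u)|\ell^{-1/4}\right).
\]
This implies (\ref{F bound}). By (\ref{K bound}) and dominated convergence, $(R\,1_{\R\setminus E_\ell}-1)K_s(u,\cdot)\to0$ in $L^2(\R)$, uniformly for bounded $u$. This gives (\ref{F repr}).
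\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: kernel}]
A function in $\mathcal H_s$ of norm at most $1$ satisfies (\ref{hyp F}) for all large $L$, so (i) follows from (\ref{F repr}). The space $\mathcal H_s$ is invariant under $F(\zeta)\mapsto\overline{F(\bar\zeta)}$. Applying (i) at the point $v$ to $F(\zeta)=\overline{K_s(u,\bar\zeta)}$ and taking complex conjugates, we get (ii). Part (iii) follows from property (d).
\end{proof}

\section{Critical behavior of the eigenvalues}\label{section 3}

We prove Theorems \ref{theorem: main} and \ref{theorem: double} together. Write $k=n-N$, so that $k=\bigO(\kappa_N^h)$. In the setting of Theorem \ref{theorem: main} we have $k=s_N=s=0$, and all terms which involve the Green function are to be omitted. The letters $C,c$ denote positive constants which do not depend on $N$.

\subsection{The obstacle function near a singular point}

Near $p=0$ we use the coordinate $z=x+iy$ given by $w=\gamma(z)$, and we keep the names $Q,\check Q,U,g,S$ for the pulled back objects. In this coordinate, $S$ contains $E$ near $0$ and lies in the region $|y|\leq C|z|^{\nu-1}$.

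\begin{lemma}\label{lemma: local}
There is a function $a(z)$, analytic near $0$, such that as $z\to0$,
\begin{align}
Q-2\Re a&=2\Delta_0y^2(1+\bigO(|z|)),\label{Q local}\\
\check Q-2\Re a&=-\Delta_0b(0)\Re\theta_0(z)+\bigO(|z|^{\nu+1/2}).\label{Qcheck local}
\end{align}
For small $z$ with $x\in E$ we have $U(z)\geq c\,\mathrm{dist}(z,S)^2$. At a cusp we also have
\begin{equation}\label{U ahead}
U(z)\geq c|z|^\nu,\qquad\mbox{for small $z$ with $x\geq-|y|$}.
\end{equation}
\end{lemma}
\begin{proof}
Write $\partial Q(z)=Q_1(z,\bar z)$, with $Q_1$ analytic in two variables. Define $a$ by $a'(z)=Q_1(z,z)$ and $a(0)=Q(0)/2$. Then $Q-2\Re a$ and its gradient vanish on the real axis, and its Laplacian at $0$ is $4\Delta_0$. This proves (\ref{Q local}).

By (\ref{shape}), the boundary of $S$ is the image of a real interval under analytic maps of the form
\begin{align*}
T(\tau)&=-\tau^2\pm\tfrac i2b(0)\tau^{2m+1}+\bigO(\tau^{2m+2}),&&\mbox{at a cusp},\\
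T(\tau)&=\tau\pm\tfrac i2b(0)\tau^{m}+\bigO(\tau^{m+1}),&&\mbox{at a double point}.
\end{align*}
At a cusp, one choice of the sign gives Sakai's conformal map from an upper half disk onto the complement of $S$ near $0$. There $\tau=iz^{1/2}(1+\bigO(|z|^{1/2}))$. At a double point, the two maps send an upper and a lower half disk onto the two local components of the complement.

Let $T^*(\tau)=\overline{T(\bar\tau)}$. The function $\partial\check Q$ is analytic off $S$ and continuous, and by (\ref{EL}) it equals $\partial Q$ on $S$. Hence $\partial\check Q(T(\tau))=Q_1(T(\tau),T^*(\tau))$ for real $\tau$, and therefore on the whole half disk. It follows that
\begin{equation}\label{Schwarz}
\partial(\check Q-2\Re a)\circ T=Q_1(T,T^*)-Q_1(T,T)=\Delta_0(T^*-T)(1+\bigO(\tau)),
\end{equation}
and this function is analytic at $\tau=0$. To leading order, $T^*-T$ is a constant multiple of $z^{\nu-1}$. The constant can be read off on $\partial S$, where $T^*-T=-2iy$. In both cases we obtain
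\[
\partial(\check Q-2\Re a)=-\tfrac12(-1)^m\Delta_0b(0)\,\theta_0'(z)\left(1+\bigO(|z|^{1/2})\right),\qquad z\notin S.
\]
We integrate this from $0$ along the images of rays under $T$. At a cusp, the result and (\ref{Q local}) give $U(x)\sim(-1)^m\Delta_0b(0)\theta_0(x)$ as $x\searrow0$, so (\ref{EL}) forces $m$ to be even. We have thus proved (\ref{Qcheck local}) off $S$. On $S$, both $\check Q-2\Re a=Q-2\Re a$ and $\Re\theta_0$ are $\bigO(|z|^{2\nu-2})$, and $2\nu-2\geq\nu+\frac12$.

By (\ref{Schwarz}), the second derivatives of $\check Q-2\Re a$ off $S$ are $\bigO(|z|^{\nu-2})$. Hence $U_{yy}\geq2\Delta_0$ off $S$ for small $z$. If $x\in E$, the vertical segment from $z$ to $x$ meets $S$. At the first point where it does, $U=U_y=0$. This gives $U\geq c\,\mathrm{dist}(z,S)^2$.

Finally, subtract (\ref{Qcheck local}) from (\ref{Q local}). In a narrow sector around the positive axis, $\Re\theta_0\geq c|z|^\nu$. In the rest of the region $x\geq-|y|$, the term $2\Delta_0y^2\geq c|z|^2$ dominates. This proves (\ref{U ahead}).
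\end{proof}

In the setting of Theorem \ref{theorem: double}, $g\circ T$ is non-negative and harmonic on the half disk, and it vanishes on the diameter. By reflection,
\begin{equation}\label{g local}
g=g_0\mm(z)+g_1y+\bigO(|z|^{h+1/2}),\qquad |\nabla g|\leq C|z|^{h-1}\ \mbox{ off $S$},
\end{equation}
where $g_1$ is real and $g_1=0$ at a cusp. Hopf's lemma gives $g_0>0$. The rest of $\partial S$ is regular. Consequently $g$ is H\"older continuous with exponent $h$, and the harmonic measure $\omega=\frac1{2\pi}\Delta g$ has density at most $C|w|^{h-1}$ with respect to arc length.

\subsection{Construction of the global weight}

Define
\begin{equation}
\Phi_N=N\check Q+2kg,
\end{equation}
so that $\Phi_N=2n\log|w|+\bigO(1)$ as $w\to\infty$ for fixed $N$.

\begin{lemma}\label{lemma: weight}
For large $N$ the following holds.
\begin{itemize}
\item[(i)] $\Phi_N+2\log(1+|w|^2)\leq NQ+C$ almost everywhere.
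\item[(ii)] There is a subharmonic function $\widetilde\Phi_N$ on $\C$ with $|\widetilde\Phi_N-\Phi_N|\leq C\log^2N$.
\item[(iii)] If $P$ is a polynomial of degree less than $n$, then $|P|^2\leq CN^2e^{\Phi_N}\int|P|^2e^{-NQ}dA$ on $\C$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The growth condition on $Q$ gives $2\log(1+|w|^2)\leq\frac12NU+C$ almost everywhere. This is enough if $k\leq0$. For $k>0$ we claim that
\begin{equation}\label{gU}
g\leq C(U^{h/\nu}+U).
\end{equation}
Away from $S$ we have $g\leq CU$. Near regular boundary points, $g\leq C\,\mathrm{dist}(\cdot,S)\leq CU^{1/2}$. Near $p$ with $x\in E$, Lemma \ref{lemma: local} gives $g\leq C\,\mathrm{dist}(\cdot,S)^h\leq CU^{h/2}$. Near a cusp with $x>0$, (\ref{U ahead}) gives $g\leq C|z|^{1/2}\leq CU^{h/\nu}$. This proves (\ref{gU}). Since $k\leq CN^{h/\nu}$, we get $2kg\leq C(NU)^{h/\nu}+o(N)U\leq\frac12NU+C$.

\medskip

(ii) For $k\geq0$ take $\widetilde\Phi_N=\Phi_N$. Let $k<0$ and $r=N^{-1/2}$, and write $M_r$ for averaging over disks of radius $r$. Split $\omega=\omega_0+\omega_1$, where $\omega_0$ is the restriction to $|w|<\kappa_N^{-1}\log N$. Then $j:=|k|\omega_0(\C)\leq C\log N$. With $G_0(w)=\int\log|w-w'|d\omega_0(w')$, put
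\[
\widetilde\Phi_N=NM_{3r}\check Q-2|k|M_rg+\left(2|k|M_rG_0-jM_{3r}\check Q\right).
\]
The first term is $N\check Q+\bigO(1)$, because $\Delta\check Q$ is bounded. The second is $2kg+\bigO((\kappa_Nr)^h)=2kg+o(1)$. The term in brackets is $\bigO(j\log N)$ on $\C$, because the logarithms at infinity cancel.

It remains to show that
\[
\tfrac1{4\pi}\Delta\widetilde\Phi_N=(N-j)M_{3r}\mu-|k|M_r\omega_1\geq0.
\]
Suppose that the disk $B(w,r)$ contains a point $w_0$ of the support of $\omega_1$. Then $t=|w_0|\geq\kappa_N^{-1}\log N$, which is much larger than $r$. We have
\[
|k|\omega_1(B(w,r))\leq C\kappa_N^h\,rt^{h-1}\leq C\kappa_Nr.
\]
On the other hand, (\ref{shape}) and the regularity of $\partial S\setminus\{p\}$ give
\[
N\mu(B(w,3r))\geq N\mu(B(w_0,2r))\geq cNr\min(r,t^{\nu-1})\geq cr\min\left(N^{1/2},\kappa_N(\log N)^{\nu-1}\right).
\]
The ratio of the second quantity to the first tends to infinity uniformly in $w$, which proves the inequality.

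\medskip

(iii) On $S$ we have $\Phi_N=NQ$, and the bound follows from the mean value inequality on a disk of radius $1/N$. Off $S$, the function $\log|P|^2-\Phi_N$ is subharmonic and tends to $-\infty$ at infinity. The maximum principle extends the bound to $\C$.
\end{proof}

\subsection{Re-scaling of the weighted polynomials}

Put
\[
L=(\log N)^{10},\qquad \epsilon_N=\kappa_N/\lambda_N,\qquad \zeta=\kappa_Nz=u+i\epsilon_N\eta,\qquad a_N(z)=Na(z)-ikg_1z.
\]
Since $\nu\geq3$, $\epsilon_N$ decays like a power of $N$. By (\ref{Q local}), (\ref{Qcheck local}), (\ref{g local}), and (\ref{sN}), we have uniformly for $|\zeta|\leq2L$ that
\begin{align}
\Phi_N-2\Re a_N&=-2\Re\theta_{s_N}(\zeta)+o(1),\label{match}\\
W_N(u,\eta):=\pi^{-1/2}|\gamma'(z)|^2e^{-NQ+2\Re a_N}&=\pi^{-1/2}\exp\left(-\eta^2+\bigO(N^{-c}(1+\eta^2))\right).\label{W}
\end{align}
For bounded $s'$, the function $\Re\theta_{s'}$ is H\"older continuous on $|\zeta|\leq2L$ with exponent $\frac12$ and constant $CL^\nu$. Hence, on this disk,
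\begin{equation}\label{Holder}
\left|\Re\theta_{s'}(\zeta+i\epsilon_N\eta')-\Re\theta_{s'}(\zeta)\right|\leq N^{-c}|\eta'|^{1/2}.
\end{equation}

Let $\mathcal P_N$ be the space of functions
\[
F(\zeta)=P(\gamma(z))e^{-a_N(z)},\qquad \deg P<n,\qquad\mbox{with the norm}\quad \|F\|_N^2=\frac{\kappa_N\lambda_N}{\sqrt\pi}\int_\C|P|^2e^{-NQ}dA.
\]
The disk $|\zeta|\leq2L$ contributes $\iint|F(u+i\epsilon_N\eta)|^2W_N\,du\,d\eta$ to $\|F\|_N^2$. Let $\mathcal K_N(\zeta,\zeta')$ be the reproducing kernel of $\mathcal P_N$, so that
\begin{equation}\label{extremal}
\mathcal K_N(\zeta,\zeta)=\sup\{|F(\zeta)|^2:\ F\in\mathcal P_N,\ \|F\|_N\leq1\}.
\end{equation}
With $c_N=e^{-i\Im a_N}$, the expression under the limit in (\ref{limit}) equals
\[
\mathcal K_N(u+i\epsilon_N\eta,v+i\epsilon_N\xi)\,\big(W_N(u,\eta)W_N(v,\xi)\big)^{1/2}(1+o(1)).
\]
It is therefore enough to prove that
\begin{equation}\label{goal}
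\mathcal K_N(\zeta,\zeta')\to K_s(\zeta,\overline{\zeta'})\qquad\mbox{locally uniformly in $\C^2$}.
\end{equation}
We fix $\sigma>0$, and we take $N$ so large that $|s_N-s|\leq\sigma$.

\subsection{Upper bound}\label{section: upper}

Let $F\in\mathcal P_N$ with $\|F\|_N\leq1$. By Lemma \ref{lemma: weight} (iii), (\ref{match}), and (\ref{mm}),
\begin{equation}\label{crude}
|F(\zeta)|\leq N^Ce^{-\Re\theta_{s-\sigma}(\zeta)},\qquad|\zeta|\leq2L.
\end{equation}
By (\ref{W}), the Gaussian average of $\int_{-L}^L|F(u+i\epsilon_N\eta)|^2du$ over $|\eta|\leq\log N$ is at most $1+o(1)$. We can thus choose $\eta'$ with $|\eta'|\leq\log N$ such that $\widetilde F(\zeta)=F(\zeta+i\epsilon_N\eta')$ satisfies
\[
\int_{-L}^L|\widetilde F(x)|^2dx\leq1+o(1).
\]
We have $L^{1/9}/\log N\to\infty$. By (\ref{crude}) and (\ref{Holder}), $\widetilde F$ therefore satisfies (\ref{hyp F}) with $s$ replaced by $s-\sigma$. Apply (\ref{F repr}) at the point $\zeta-i\epsilon_N\eta'$, and use the Cauchy-Schwarz inequality and Proposition \ref{prop: kernel} (ii). All error terms are uniform in $F$, so (\ref{extremal}) gives
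\begin{equation}\label{upper}
\mathcal K_N(\zeta,\zeta)\leq K_{s-\sigma}(\zeta,\bar\zeta)+o(1),\qquad\mbox{uniformly for $\zeta$ in compact sets}.
\end{equation}

\subsection{Lower bound}

We first show that entire functions with a little extra decay are limits of weighted polynomials.

\begin{lemma}\label{lemma: approx}
Let $F$ be entire, and suppose that
\begin{equation}\label{decay}
|F(\zeta)|\leq C\exp\left(-\Re\theta_{s+\sigma}(\zeta)-c|\zeta|^{1/4}\right),\qquad\zeta\in\C.
\end{equation}
Then there exist $F_N\in\mathcal P_N$ such that $F_N\to F$ locally uniformly and $\|F_N\|_N\to\|F\|_{L^2(\R)}$.
\end{lemma}
\begin{proof}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ for $|\zeta|\leq1$, and supported in $|\zeta|<2$. Define a compactly supported function of $w=\gamma(z)$ by
\[
f_0(w)=\chi(\zeta/L)F(\zeta)e^{a_N(z)}.
\]
The function $\bar\partial f_0$ is supported in $L\leq|\zeta|\leq2L$. By (\ref{match}), (\ref{decay}), and $s_N\leq s+\sigma$, we have
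\begin{equation}\label{dbar small}
\int|\bar\partial f_0|^2e^{-\Phi_N}dA\leq N^Ce^{-cL^{1/4}}.
\end{equation}

Let $\varphi=(1-\frac1n)\widetilde\Phi_N$. This function is subharmonic. By Lemma \ref{lemma: weight} (ii), we have $\varphi\leq\Phi_N+C\log^2N$ on $\C$ and $\varphi\geq\Phi_N-C\log^2N$ near $p$. H\"ormander's theorem \cite[Theorem 4.4.2]{H}, which holds for any subharmonic weight, gives a solution to $\bar\partial f_1=\bar\partial f_0$ with
\begin{equation}\label{Hormander}
\int|f_1|^2e^{-\varphi}(1+|w|^2)^{-2}dA\leq\int|\bar\partial f_0|^2e^{-\varphi}dA.
\end{equation}
The function $P=f_0-f_1$ is entire. Since $\varphi=2(n-1)\log|w|+\bigO(1)$ at infinity, (\ref{Hormander}) forces $P$ to be a polynomial of degree less than $n$. Let $F_N\in\mathcal P_N$ be the corresponding function.

We have $L^{1/4}=(\log N)^{5/2}$. By (\ref{dbar small}) and (\ref{Hormander}),
\[
\int|f_1|^2e^{-\Phi_N}(1+|w|^2)^{-2}dA\leq\exp\left(C\log^2N-c(\log N)^{5/2}\right),
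\]
which is smaller than any power of $N$. By Lemma \ref{lemma: weight} (i), the same is true for $\int|f_1|^2e^{-NQ}dA$. On a compact set in the $\zeta$-plane, $F-F_N=f_1e^{-a_N}$ is analytic, and by (\ref{match}) it tends to $0$ in $L^2$. Hence $F_N\to F$ locally uniformly. Furthermore,
\[
\|F_N\|_N=\left(\iint\chi(\zeta/L)^2|F(u+i\epsilon_N\eta)|^2W_N(u,\eta)\,du\,d\eta\right)^{1/2}+o(1).
\]
By (\ref{W}), (\ref{Holder}), and (\ref{decay}), the integrand is at most $C\exp(-c|u|^{1/4}-\frac14\eta^2)$. It converges pointwise to $\pi^{-1/2}e^{-\eta^2}|F(u)|^2$. Dominated convergence completes the proof.
\end{proof}

To produce functions which satisfy (\ref{decay}), we use the classical multiplier
\[
B(t)=\prod_{j=1}^\infty\frac{\sin(\sigma t/2j^2)}{\sigma t/2j^2}.
\]
It is entire and even, and $B(0)=1$. We have $|\sin t/t|\leq e^{|\Im t|}\min(1,|t|^{-1})$ and $\sum_j(2j^2)^{-1}<1$. Each factor with $\sigma|t|\geq2ej^2$ gains a factor $e^{-1}$, so
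\[
|B(t)|\leq e^{\sigma|\Im t|}\min\left(1,Ce^{-c|t|^{1/2}}\right).
\]
For $0<\delta\leq1$, put $B_\delta(\zeta)=B(i\delta\zeta^{1/2})$ at a cusp and $B_\delta(\zeta)=B(\delta\zeta)$ at a double point. Then $B_\delta$ is entire, and
\[
|B_\delta(\zeta)|\leq e^{\sigma\mm(\zeta)}\min\left(1,C_\delta e^{-c_\delta|\zeta|^{1/4}}\right).
\]

Fix $v\in\C$. By (\ref{K bound}) and (\ref{mm}), the function $F=K_{s+2\sigma}(\bar v,\cdot)B_\delta$ satisfies (\ref{decay}). Lemma \ref{lemma: approx} and (\ref{extremal}) imply that
\[
\|F\|_{L^2(\R)}^2\,\liminf_{N\to\infty}\mathcal K_N(v,v)\geq|F(v)|^2.
\]
Now let $\delta\to0$. By dominated convergence and Proposition \ref{prop: kernel} (ii), both $F(v)$ and $\|F\|^2_{L^2(\R)}$ tend to $K_{s+2\sigma}(v,\bar v)\geq0$. Therefore
\begin{equation}\label{lower}
\liminf_{N\to\infty}\mathcal K_N(v,v)\geq K_{s+2\sigma}(v,\bar v).
\end{equation}

\subsection{Convergence of the kernels}

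Let $\sigma\to0$ in (\ref{upper}) and (\ref{lower}). By Proposition \ref{prop: kernel} (iii), $\mathcal K_N(\zeta,\zeta)\to K_s(\zeta,\bar\zeta)$ for every $\zeta\in\C$. The kernels $\mathcal K_N(\zeta,\zeta')$ are analytic in $(\zeta,\overline{\zeta'})$. By (\ref{upper}) and the Cauchy-Schwarz inequality they are locally uniformly bounded, so they form a normal family. A function which is analytic in $(\zeta,\overline{\zeta'})$ is determined by its values for $\zeta=\zeta'$. Every limit point is thus equal to $K_s(\zeta,\overline{\zeta'})$. This gives (\ref{goal}) and proves Theorems \ref{theorem: main} and \ref{theorem: double}.

\subsection{The outermost eigenvalue at a cusp}

To prove Corollary \ref{corollary}, we estimate the expected number of eigenvalues in three parts of the region $\{|z|<r_0,\ u>A\}$.

Where $|\zeta|\geq\frac14L^{1/2}$, we have $x\geq-|y|$. Lemma \ref{lemma: weight} (iii), (\ref{U ahead}), and (\ref{g local}) then give
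\[
\mathbf K_{n,N}(w,w)\leq CN^2e^{\Phi_N-NQ}\leq CN^2\exp\left(-c|\zeta|^\nu+C|\zeta|^{1/2}\right).
\]
The contribution of this part tends to $0$.

Where $|\zeta|\leq\frac14L^{1/2}$, the intensity in the coordinates $(u,\eta)$ is $\mathcal K_N(\zeta,\zeta)W_N(u,\eta)$. For $|\eta|\geq\log N$ it is at most $N^Ce^{-\eta^2/4}$, by (\ref{crude}), (\ref{Holder}), and (\ref{W}). This contribution also tends to $0$.

For $|\eta|\leq\log N$, we apply (\ref{F bound}) to the function $\widetilde F$ of Section \ref{section: upper}. By (\ref{bounds}) and Cauchy's estimate, $\psi$ and $\psi'$ decay faster than any exponential in the half strip $\Re\zeta\geq A$, $|\Im\zeta|\leq1$. So does $K_{s-\sigma}(\zeta,\bar\zeta)$. The intensity in this part is therefore at most $Ce^{-u-\eta^2/2}$.

It follows that the probability of an eigenvalue in the region but outside the rectangle $A<u\leq A'$, $|\eta|\leq A'$ is small when $A'$ is large, uniformly for large $N$. On the rectangle, (\ref{limit}) and Hadamard's inequality show that the Fredholm series for the gap probability converges. Letting $A'\to\infty$, we find that $\mathrm{Prob}(X_N\leq A)$ tends to the Fredholm determinant of $I-K_s\otimes\Pi$ on $L^2((A,\infty)\times\R)$, where $\Pi$ has the kernel $\pi^{-1/2}e^{-(\eta^2+\xi^2)/2}$. Since $\Pi$ is a projection of rank one, this determinant equals $\det(I-K_s)_{L^2(A,\infty)}$. This proves Corollary \ref{corollary}.

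\end{document}
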